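\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathcal C}
\newcommand{\Sy}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ord}{ord}
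\DeclareMathOperator{\dlog}{dlog}

\title{A proof of the list 1--2--3 conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The list 1--2--3 conjecture of Bartnicki, Grytczuk and Niwczyk states that the
edges of a graph without isolated edges can be weighted from arbitrary lists of
three numbers so that adjacent vertices receive different sums. We prove it, in
the stronger form proposed by Wong and Zhu. The proof rests on a support
criterion, valid in characteristic zero, for a product of linear forms to
contain a monomial with small exponents. Successive puncturing reduces the
criterion to a critical case, which we settle using logarithmic forms on the
complement of a hyperplane arrangement. The criterion also yields the 1--2--3
conjecture for uniform hypergraphs and Kahn's permanent conjecture in
characteristic zero.
\end{abstract}

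\section{Introduction}

A weighting of the edges of a graph induces a colouring of its vertices, in
which the colour of a vertex is the sum of the weights of the edges containing
it. The two ends of an isolated edge always get the same colour, and on a
triangle the colouring is proper only if three different weights are used.
Karo\'nski, \L uczak and Thomason~\cite{KLT} conjectured that the weights
$1,2,3$ suffice for every graph without isolated edges. Kalkowski, Karo\'nski
and Pfender~\cite{KKP} showed that $1,\ldots,5$ suffice, and the conjecture was
proved by Keusch~\cite{Keusch}.

These proofs adjust the weights in small steps and depend on their being
consecutive integers. Bartnicki, Grytczuk and Niwczyk~\cite{BGN} conjectured
that only the number of available weights matters, so that each edge may be
given its own list of three numbers. Wong and Zhu~\cite{WZ1} strengthened this
by adding a prescribed constant at every vertex; see
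Conjecture~\ref{conj:list}. The approach proposed in~\cite{BGN} is algebraic.
The difference between the colours of two adjacent vertices is a linear form in
the weights. By Alon's Combinatorial Nullstellensatz~\cite{Alon}, it is enough
to find, in the product of these forms, a monomial in which no variable has
exponent larger than two. The coefficients of such monomials are, up to
factorials, permanents of matrices with entries of both signs, and the
difficulty is to rule out that all of them cancel.

The same difficulty appears in other questions. Kahn conjectured that, for every
nonsingular $k\times k$ matrix $A$, the matrix $(A\mid A)$ has a $k\times k$
submatrix with nonzero permanent; see~\cite{Yu1}. Anholcer et al.~\cite{ABG}
conjectured a bound on the exponents for an arbitrary product of linear forms,
depending only on the supports of the forms, and pointed out that it would
imply a generalization of the 1--2--3 conjecture. They proved it for forms with
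non-constant coefficients, provided that these may first be permuted within
each form. In characteristic three, Yu~\cite{Yu3} recently obtained nonzero
permanents from lower bounds on the supports of the subspaces of the row space,
that is, on its generalized Hamming weights~\cite{Wei}.

The list conjecture was verified in~\cite{BGN} for complete graphs, complete
bipartite graphs and trees. Wong and Zhu~\cite{WZ2} proved that lists of size
three suffice for all graphs if each vertex may also choose between two
constants. Without this freedom, the first bound independent of the graph was
obtained by Cao~\cite{Cao}, with lists of size $17$. Zhu~\cite{Zhu} lowered it
to $5$, which is the best general bound known to us.

We prove the conjecture for all graphs.

\begin{thm}\label{thm:main}
Let $G=(V,E)$ be a finite simple graph without isolated edges, and let $\F$ be
a field of characteristic zero. For $v\in V$ let $c_v\in\F$, and for $e\in E$
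let $L_e\subseteq\F$ have three elements. Then there are weights $x_e\in L_e$
such that
$$
c_u+\sum_{e\ni u}x_e\ne c_v+\sum_{e\ni v}x_e
\qquad\text{for every }uv\in E.
$$
\end{thm}

Theorem~\ref{thm:main} follows from a criterion which depends only on which
variables occur in which forms.

\begin{thm}[Support criterion]\label{thm:criterion}
Let $\ell_1,\ldots,\ell_k$ be linear forms in $x_1,\ldots,x_n$ over a field of
characteristic zero, and let $m_1,\ldots,m_k\ge1$ and $w_1,\ldots,w_n\ge0$ be
integers. For $J\subseteq\{1,\ldots,k\}$, let $\supp(J)$ be the set of indices
$i$ such that $x_i$ occurs in some $\ell_j$ with $j\in J$. Suppose that
\begin{equation}\label{eq:hyp}
\sum_{i\in\supp(J)}w_i\ \ge\ \sum_{j\in J}(m_j+1)-1
\qquad\text{for every }J.
\end{equation}
Then some monomial dividing $x_1^{w_1}\cdots x_n^{w_n}$ has nonzero coefficient
in $\ell_1^{m_1}\cdots\ell_k^{m_k}$.
\end{thm}

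For example, a complex matrix with $k$ rows has a $k\times k$ submatrix with
nonzero permanent as soon as, for every $t$, any $t$ of its rows have nonzero
entries in at least $2t-1$ columns. Condition~\eqref{eq:hyp} is sharp for every
$k$; see Remark~\ref{rem:sharp}.

\subsection*{Outline of the proof}

Our puncturing step parallels one in the proof of the generalized packing--covering conjecture
by Alfarano, Marino, Neri and Trombetti~\cite[Section~3.3]{AMNT}. They find a
subcode with small support, puncture that support, and repeat the argument on
the shorter code, so that dimensions and support sizes add up along a chain of
subcodes. We use the same additivity for the subcodes spanned by subfamilies of the
forms $\ell_j$. In~\cite{AMNT} the small supports come from counting vectors in
a Hamming ball. That count is not available over an infinite field, and here
they come from the boundary of the complement of a hyperplane arrangement. The
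geometric part adapts the method of Esnault, Schechtman and Viehweg~\cite{ESV}.

Write $P=\prod_j\ell_j^{m_j}$ and $x^w=\prod_ix_i^{w_i}$, and suppose that
Theorem~\ref{thm:criterion} fails.

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*,align=left]
\item \emph{Puncturing.} If a proper subfamily attains equality in
\eqref{eq:hyp}, we puncture its support and treat the two parts separately. In
a minimal counterexample, equality therefore holds for the whole family and for
no other; see Proposition~\ref{prop:critical}.
\item \emph{Chains of supports.} We compactify the complement of the
hyperplanes $x_i=0$ and $\ell_j=0$. Each boundary component determines a chain
of proper subfamilies. Adding up their support sizes, we find that the standard
logarithmic volume form $\omega$ has no pole along the components on which
$\prod_j\ell_j^{m_j+1}/x^w$ vanishes; see Proposition~\ref{prop:chain}.
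\item \emph{Raising the order of vanishing.} It follows that $\omega$ is
cohomologous to $hPx^{-w}\omega$ for a polynomial~$h$. Integration over a torus
shows that $x^w$ has coefficient $1$ in $hP$, which is a contradiction; see
Theorem~\ref{thm:critical}.
\item \emph{Graphs.} The forms attached to a connected graph satisfy
\eqref{eq:hyp} with $m_j=1$ and $w_i=2$, unless the graph is a tree with a
perfect matching. One more puncturing step settles these trees; see
Proposition~\ref{prop:graph}.
\end{enumerate}

Table~\ref{tab:roadmap} lists the statements that we derive from the criterion.

\begin{table}[ht]
\centering\small
\begin{tabular}{ll}
\hline
Statement & Proved in\\
\hline
List 1--2--3 conjecture, with vertex constants & Section~\ref{sec:final}\\
1--2--3 conjecture for uniform hypergraphs & Corollary~\ref{cor:hyper}\\
Kahn's permanent conjecture, in characteristic zero & Corollary~\ref{cor:kahn}\\
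Conjecture of Anholcer et al., in characteristic zero & Corollary~\ref{cor:AT}\\
\hline
\end{tabular}
\caption{Consequences of Theorem~\ref{thm:criterion}.}
\label{tab:roadmap}
\end{table}

\section{Preliminaries}\label{sec:prelim}

This section states the conjecture, sets up the language of systems of linear
forms, and records the results from the literature on which the proof depends.

\begin{notation}
We write $[n]:=\{1,\ldots,n\}$, and $\F$ always denotes a field of
characteristic zero. For a vector $w$ of $n$ nonnegative integers and
$I\subseteq[n]$, we put $x^w:=\prod_ix_i^{w_i}$ and $w(I):=\sum_{i\in I}w_i$. A
monomial \textbf{occurs} in a polynomial if its coefficient is nonzero. Graphs
and hypergraphs are finite and have no repeated edges. An edge is
\textbf{isolated} if it meets no other edge.
\end{notation}

\subsection{Edge weightings, linear forms and generalized Hamming weights}

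A graph $G=(V,E)$ is \textbf{$(1,3)$-choosable} if, for all real constants
$c_v$ and all three-element sets $L_e\subseteq\mathbb R$, there are $x_e\in L_e$
such that $v\mapsto c_v+\sum_{e\ni v}x_e$ is a proper colouring of $G$.

\begin{conjecture}[List 1--2--3 conjecture \cite{BGN,WZ1}]\label{conj:list}
Every graph without isolated edges is $(1,3)$-choosable.
\end{conjecture}

The version in~\cite{BGN} has $c_v=0$ for all $v$. The link with monomials is
the following.

\begin{proposition}[{\cite[Theorem~1.2]{Alon}}]\label{prop:CN}
Let $Q\in\F[x_1,\ldots,x_n]$, and suppose that a monomial $x^t$ of degree
$\deg(Q)$ occurs in $Q$. If $L_i\subseteq\F$ and $|L_i|>t_i$ for every $i$, then
$Q$ is nonzero at some point of $L_1\times\cdots\times L_n$.
\end{proposition}

We identify a linear form $\ell=\sum_ia_ix_i$ with the vector
$(a_1,\ldots,a_n)$. Its \textbf{support} is $\supp(\ell):=\{i:a_i\ne0\}$, and
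the support of a set of forms is the union of their supports. The $t$-th
\textbf{generalized Hamming weight} $d_t(\C)$ of a linear code
$\C\subseteq\F^n$ is the least support size of a subspace of $\C$ of dimension
$t$; see~\cite{Wei}.

\begin{definition}\label{def:system}
A \textbf{system} $\Sy$ consists of linear forms $\ell_1,\ldots,\ell_k$ in
$x_1,\ldots,x_n$, integer multiplicities $m_j\ge1$, and integer capacities
$w_i\ge0$. The forms need not be distinct. We call $\Sy$ \textbf{feasible} if a
monomial dividing $x^w$ occurs in
$$P_\Sy:=\prod_{j\in[k]}\ell_j^{m_j}.$$
For $J\subseteq[k]$, let $\supp(J)$ be the support of $\{\ell_j:j\in J\}$. The
\textbf{excess} of $J$ is
$$
\ex_\Sy(J):=w(\supp(J))-\sum_{j\in J}(m_j+1).
$$
We call $\Sy$ \textbf{admissible} if $\ex_\Sy(J)\ge-1$ for every
$J\subseteq[k]$.
\end{definition}

Theorem~\ref{thm:criterion} says that admissible systems are feasible. Taking
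$|J|=1$ shows that all forms in an admissible system are nonzero.

\subsection{Known results on logarithmic forms}\label{sec:log}

Let $M$ be the complement in $\PP^d=\PP^d(\CC)$ of a finite arrangement of
hyperplanes, which is nonempty if $d\ge1$. A \textbf{model} of $M$ is a smooth
irreducible projective variety $X$ with a morphism $\pi:X\to\PP^d$ such that
$\pi$ is an isomorphism over $M$ and $D:=X\setminus\pi^{-1}(M)$ is a divisor
with simple normal crossings. Models exist by Hironaka's
theorem~\cite{Hironaka}. We identify $M$ with $\pi^{-1}(M)$ and set
$\LL:=\pi^*\OO(1)$.

As usual, $\Omega_X^b(\log D)$ is the sheaf of $b$-forms with logarithmic poles
along $D$. In local coordinates with $D=\{z_1\cdots z_c=0\}$, it is freely
generated by the $b$-fold wedge products of
\begin{equation}\label{eq:frame}
\dlog z_1,\ \ldots,\ \dlog z_c,\ \dd z_{c+1},\ \ldots,\ \dd z_d,
\end{equation}
where $\dlog z:=\dd z/z$. If a rational function $\phi$ has neither zeros nor
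poles on $M$, then $\dlog\phi$ is a global section of $\Omega^1_X(\log D)$. We
work with the analytic topology. Since $X$ is projective, global meromorphic
forms on $X$ are rational.

The next statement is used in~\cite{ESV}. We recall how it follows from
theorems of Brieskorn and Deligne.

\begin{proposition}\label{prop:BD}
Let $X$ be a model of $M$ and let $b\ge0$. Then:
\begin{enumerate}[label=(\arabic*)]
\item $H^a(X,\Omega^b_X(\log D))=0$ for every $a\ge1$;
\item $H^0(X,\Omega^b_X(\log D))$ is spanned over $\CC$ by the $b$-fold wedge
products of the forms $\dlog(g/g')$, where $g$ and $g'$ are equations of
hyperplanes of the arrangement. In particular, its elements are closed.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A^b\subseteq H^0(X,\Omega^b_X(\log D))$ be the span in (2). By
Brieskorn~\cite[Lemme~5]{Brieskorn}, $A^b$ maps isomorphically onto
$H^b(M,\CC)$. By Deligne~\cite[Corollaire~3.2.13]{DeligneII}, for every $s$,
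$$
\dim H^s(M,\CC)=\sum_{a+b=s}\dim H^a(X,\Omega_X^b(\log D)).
$$
The left-hand side equals $\dim A^s$, and the summand with $a=0$ is at least
$\dim A^s$. Both claims follow.
\end{proof}

Finally, let $Y\subseteq X$ be a smooth divisor such that $D+Y$ is reduced and
has simple normal crossings, and put $D_Y:=D\cap Y$. Restriction and residue
give exact sequences
\begin{gather}
0\to\Omega^b_X(\log(D+Y))(-Y)\to\Omega^b_X(\log D)\to\Omega^b_Y(\log D_Y)\to0,
\label{eq:restriction}\\
0\to\Omega^b_X(\log D)\to\Omega^b_X(\log(D+Y))\to\Omega^{b-1}_Y(\log D_Y)\to0,
\label{eq:residue}
\end{gather}
where the last term of \eqref{eq:residue} is zero for $b=0$; see
\cite[Properties~2.3]{EV}.

\section{Putative systems violating the criterion}\label{sec:putative}

Here we determine the shape of a minimal counterexample to
Theorem~\ref{thm:criterion}, and then express this information as a condition
on the poles of a differential form. The coefficients of a system generate a
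finitely generated field of characteristic zero, which embeds in $\CC$. An
embedding affects neither admissibility nor feasibility, so in proving
Theorem~\ref{thm:criterion} we take $\F=\CC$.

\subsection{Puncturing and critical systems}

Let $\Sy$ be a system, let $J\subseteq[k]$, and put $F:=\supp(J)$. The
\textbf{subsystem} $\Sy_J$ consists of the forms $\ell_j$ with $j\in J$, in the
variables indexed by $F$. The \textbf{punctured system} $\Sy^J$ consists of the
other forms, in the other variables, after setting $x_i=0$ for every $i\in F$.
Both inherit their multiplicities and capacities from $\Sy$.

Part~(1) of the next lemma is the additivity of supports under puncturing that
is used in \cite[Section~3.3]{AMNT}.

\begin{lemma}\label{lem:puncture}
Let $\Sy$ be a system and let $J\subseteq[k]$.
\begin{enumerate}[label=(\arabic*)]
\item For $J'\subseteq[k]\setminus J$, we have
$\ex_{\Sy^J}(J')=\ex_\Sy(J\cup J')-\ex_\Sy(J)$.
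\item If $\Sy_J$ and $\Sy^J$ are feasible, then so is $\Sy$.
\end{enumerate}
\end{lemma}

\begin{proof}
The support of $J'$ in $\Sy^J$ is $\supp(J\cup J')\setminus F$, which gives~(1).

For (2), write $P_\Sy=P_{\Sy_J}(P_{\Sy^J}+Q)$, where every monomial of $Q$
involves a variable indexed by $F$. In these variables, the monomials of
$P_{\Sy_J}Q$ have larger degree than those of $P_{\Sy_J}P_{\Sy^J}$. So every
monomial occurring in the latter product occurs in $P_\Sy$. Its two factors
have no variable in common, and hence the product of a monomial occurring in
$P_{\Sy_J}$ and one occurring in $P_{\Sy^J}$ occurs in it.
\end{proof}

\begin{definition}
A system is \textbf{critical} if $n\ge2$, $\supp([k])=[n]$, and
\begin{equation}\label{eq:critical}
\ex_\Sy([k])=-1,\qquad \ex_\Sy(J)\ge0\quad\text{for every }J\subsetneq[k].
\end{equation}
\end{definition}

The following induction is modelled on the proof of Hall's theorem by Halmos
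and Vaughan~\cite{HV}.

\begin{proposition}\label{prop:critical}
If some admissible system is not feasible, then some critical system is not
feasible.
\end{proposition}

\begin{proof}
Among the admissible systems that are not feasible, choose $\Sy$ with
$k+n+w([n])$ minimal. The empty product is $1$, so $k\ge1$. A variable that
appears in no form could be removed, so $\supp([k])=[n]$.

Suppose that $\ex_\Sy(J)=-1$ for some $J\subsetneq[k]$. Then $J$ is nonempty, so
both $\Sy_J$ and $\Sy^J$ are smaller than $\Sy$. The first is clearly
admissible, and the second is admissible by Lemma~\ref{lem:puncture}(1). By
minimality both are feasible, contrary to Lemma~\ref{lem:puncture}(2). Hence
every proper subset of $[k]$ has nonnegative excess.

If also $\ex_\Sy([k])\ge0$, then some capacity is positive, and lowering it by
one leaves the system admissible. The new system is feasible by minimality, and
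then so is $\Sy$. Hence $\ex_\Sy([k])=-1$.

Finally, if $n=1$, then $P_\Sy$ is a nonzero multiple of a power of $x_1$ of
degree $\sum_jm_j=w_1+1-k\le w_1$, and $\Sy$ is feasible. Hence $n\ge2$.
\end{proof}

\subsection{Chains of supports and poles}\label{sec:chain}

Fix a critical system $\Sy$ and put $d:=n-1\ge1$. Let $M\subseteq\PP^d$ be the
complement of the hyperplanes $x_i=0$ and $\ell_j=0$, and let $X$ be a model of
$M$. For an irreducible component $Z$ of $D$ and a nonzero linear form $g$, let
$v_Z(g)\ge0$ be the multiplicity of $Z$ in the divisor $\pi^*\{g=0\}$. Set
\begin{equation}\label{eq:alpha}
\alpha_Z:=\sum_{j\in[k]}(m_j+1)\,v_Z(\ell_j)-\sum_{i\in[n]}w_i\,v_Z(x_i),
\qquad
\Delta:=\sum_Z\alpha_ZZ.
\end{equation}
The divisor $\Delta$ is the pullback of a divisor of degree $-\ex_\Sy([k])=1$
on $\PP^d$. Therefore,
\begin{equation}\label{eq:degreeone}
\OO_X(\Delta)\cong\LL.
\end{equation}

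Consider the form
$$
\omega:=\dlog(x_1/x_n)\wedge\cdots\wedge\dlog(x_d/x_n),
$$
which is a global section of the line bundle $\Omega^d_X(\log D)$. It vanishes
along $Z$ as a section of this bundle exactly when, as a differential form, it
has no pole along $Z$.

\begin{proposition}\label{prop:chain}
If $\alpha_Z>0$, then $\omega$ vanishes along $Z$ as a section of
$\Omega^d_X(\log D)$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:cancel}
v_Z(\ell_j)>v_Z(x_i)\qquad\text{for some }j\in[k]\text{ and some }
i\in\supp(\ell_j).
\end{equation}
Suppose that this fails, and for each integer $s\ge1$ put
$$
J_s:=\{j\in[k]:v_Z(\ell_j)\ge s\},\qquad I_s:=\{i\in[n]:v_Z(x_i)\ge s\}.
$$
Then $\supp(J_s)\subseteq I_s$. The coordinate hyperplanes have no common point,
so one of them does not contain $\pi(Z)$, and $I_s\ne[n]$. As $\supp([k])=[n]$,
it follows that $J_s\ne[k]$. By \eqref{eq:critical},
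$$
\alpha_Z=\sum_{s\ge1}\Bigl(\sum_{j\in J_s}(m_j+1)-w(I_s)\Bigr)
\le-\sum_{s\ge1}\ex_\Sy(J_s)\le0,
$$
contrary to the hypothesis. This proves \eqref{eq:cancel}.

For any basis $g_1,\ldots,g_n$ of the space of linear forms,
$$
\dlog(g_1/g_n)\wedge\cdots\wedge\dlog(g_d/g_n)
=\det(g_1,\ldots,g_n)\,\frac{x_1\cdots x_n}{g_1\cdots g_n}\,\omega.
$$
Indeed, up to a sign depending only on $n$, the left-hand side is the
contraction of $\dlog g_1\wedge\cdots\wedge\dlog g_n$ with the Euler vector
field on $\CC^n$. Take $i$ and $j$ as in \eqref{eq:cancel}, and let $a\ne0$ be
the coefficient of $x_i$ in $\ell_j$. Apply the formula to the basis obtained
from $x_1,\ldots,x_n$ by replacing $x_i$ with $\ell_j$. The left-hand side is a
global section $\omega'$ of $\Omega^d_X(\log D)$, and
$$
\omega=\frac{\ell_j}{a\,x_i}\,\omega'.
$$
The function $\ell_j/x_i$ vanishes along $Z$ by \eqref{eq:cancel}.
\end{proof}

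\section{Exclusion of the critical systems}\label{sec:exclusion}

We now prove that critical systems are feasible. Two lemmas are needed. The
first exploits \eqref{eq:degreeone}, and the second exploits
Proposition~\ref{prop:chain}. The conjecture and the other applications are
derived at the end of the section.

\subsection{A vanishing lemma}

\begin{lemma}\label{lem:vanishing}
Let $X$ be a model of the complement of a hyperplane arrangement in $\PP^d$. If
$0\le b<d$, then
$$
H^a\bigl(X,\Omega^b_X(\log D)\otimes\LL^{-1}\bigr)=0
\qquad\text{for every }a\ge0.
$$
\end{lemma}

\begin{proof}
We begin with $a=0$. Let $\sigma$ be a global section, and let
$x_1,\ldots,x_{d+1}$ be homogeneous coordinates, viewed as sections of $\LL$.
Each $x_i\sigma$ is a global section of $\Omega^b_X(\log D)$, so it is closed by
Proposition~\ref{prop:BD}(2). Put $\theta:=x_{d+1}\sigma$ and
$z_i:=x_i/x_{d+1}$. Since $\theta$ and $z_i\theta$ are closed,
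$\dd z_i\wedge\theta=0$ for every $i\in[d]$. As $b<d$, this forces $\theta=0$.

For $a\ge1$ we use induction on $d$. Let $H\subseteq\PP^d$ be a general
hyperplane and put $Y:=\pi^*H$, so that $\OO_X(Y)\cong\LL$. The linear system of
these pullbacks has no base points. By Bertini's theorem, $Y$ is smooth, has no
component inside $D$, and $D+Y$ has simple normal crossings. Thus $Y$ is a model
of $M\cap H$, the complement of the induced arrangement in $H\cong\PP^{d-1}$.

By Proposition~\ref{prop:BD}(1), the second and third terms of
\eqref{eq:restriction} have no cohomology in positive degree. By
Proposition~\ref{prop:BD}(2), the map between their spaces of global sections is
onto, because every hyperplane of the induced arrangement is the trace of a
hyperplane of the original one. Hence
$$
H^a\bigl(X,\Omega^b_X(\log(D+Y))\otimes\LL^{-1}\bigr)=0\qquad\text{for }a\ge1.
$$
Now tensor \eqref{eq:residue} with $\LL^{-1}$. The third term has no cohomology
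in any degree: it is zero if $b=0$, and otherwise the lemma applies to it by
induction, since $0\le b-1<d-1$. The first two terms therefore have the same
cohomology, and the claim follows.
\end{proof}

\subsection{Raising the order of vanishing}

For a divisor $A=\sum_Za_ZZ$ supported on $D$, set
$$
\K^b(A):=\Omega^b_X(\log D)\otimes\OO_X(-A),
$$
regarded as a sheaf of meromorphic forms. In the coordinates of
\eqref{eq:frame}, its sections are the forms $z_1^{a_1}\cdots z_c^{a_c}\theta$
with $\theta$ logarithmic, where $a_i$ is the coefficient of $\{z_i=0\}$ in $A$.
The exterior derivative preserves this shape, so $\K^\bullet(A)$ is a complex.
Its restriction to $M$ is the holomorphic de Rham complex.

The next lemma goes back to Deligne~\cite{DeligneED}; see also
\cite[Section~2]{EV}. We include its short proof.

\begin{lemma}\label{lem:raise}
If $a_Z\ne0$, then the inclusion $\K^\bullet(A+Z)\subseteq\K^\bullet(A)$ is a
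quasi-isomorphism.
\end{lemma}

\begin{proof}
The two complexes agree away from $Z$. Near a point of $Z$, take coordinates as
in \eqref{eq:frame} with $Z=\{z_1=0\}$, and let $\iota$ be contraction with the
vector field $z_1\,\partial/\partial z_1$. It preserves both complexes, and
$\dd\iota+\iota\dd$ is the Lie derivative along this field. If $\theta$ is a
wedge product of the forms \eqref{eq:frame}, $f$ is holomorphic, and
$z^a:=z_1^{a_1}\cdots z_c^{a_c}$, then
$$
(\dd\iota+\iota\dd)(z^af\theta)
=z^a\Bigl(a_Zf+z_1\frac{\partial f}{\partial z_1}\Bigr)\theta.
$$
So $\dd\iota+\iota\dd$ acts on $\K^\bullet(A)/\K^\bullet(A+Z)$ as multiplication
by $a_Z\ne0$. The quotient complex is therefore exact.
\end{proof}

\begin{theorem}\label{thm:critical}
Every critical system over $\CC$ is feasible.
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{sec:chain}, and write $\HH$ for
hypercohomology.

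We first replace $\omega$ by a cohomologous section of $\K^d(\Delta)$. Set
$$
A:=\sum_Z\min\{\alpha_Z,1\}\,Z.
$$
By Proposition~\ref{prop:chain}, $\omega$ is a global section of $\K^d(A)$. As
this is the last term of the complex, $\omega$ defines a class in
$\HH^d(X,\K^\bullet(A))$. One passes from $A$ to $\Delta$ by repeatedly adding a
component whose coefficient is already positive. Lemma~\ref{lem:raise} therefore
shows that the second of the natural maps
$$
H^0\bigl(X,\K^d(\Delta)\bigr)\longrightarrow
\HH^d\bigl(X,\K^\bullet(\Delta)\bigr)\longrightarrow
\HH^d\bigl(X,\K^\bullet(A)\bigr)
$$
is an isomorphism. By \eqref{eq:degreeone} and Lemma~\ref{lem:vanishing}, the
sheaves $\K^b(\Delta)$ with $b<d$ have no cohomology in any degree, so the first
map is an isomorphism too. Hence some $\eta\in H^0(X,\K^d(\Delta))$ has the same
class as $\omega$. Restricting to $M$, we obtain
\begin{equation}\label{eq:cohomologous}
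[\eta]=[\omega]\qquad\text{in }\HH^d(M,\Omega^\bullet_M)=H^d(M,\CC).
\end{equation}

Next we describe $\eta$. The form $\omega$ has no zeros on $M$, so
$\eta=\phi\,\omega$ for a rational function $\phi$ on $\PP^d$ that is regular on
$M$. Let $H$ be a hyperplane of the arrangement, let $Z$ be its strict transform
in $X$, and let $J_H$ be the set of indices $j$ with $H=\{\ell_j=0\}$. The map
$\pi$ is an isomorphism over a general point of $H$, so the differential form
$\eta$ has order at least $\alpha_Z-1$ along $H$.

If $H=\{x_i=0\}$, then $\omega$ has a simple pole along $H$, and
$$
\ord_H(\phi)\ge\alpha_Z=\sum_{j\in J_H}(m_j+1)-w_i\ge\sum_{j\in J_H}m_j-w_i.
$$
If $H$ is not a coordinate hyperplane, then $\omega$ has order zero along $H$
and $J_H$ is nonempty, so
$$
\ord_H(\phi)\ge\alpha_Z-1=\sum_{j\in J_H}(m_j+1)-1\ge\sum_{j\in J_H}m_j.
$$
Consequently, the rational function $h:=\phi\,x^w/P_\Sy$ on $\CC^n$ has no pole
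along any hypersurface. It is therefore a polynomial, and
\begin{equation}\label{eq:eta}
\eta=\frac{hP_\Sy}{x^w}\,\omega,
\end{equation}
where $hP_\Sy$ is homogeneous of degree $w([n])$.

Finally, consider the torus
$$
T:=\bigl\{|x_i/x_n|=\varepsilon^{n-i}\text{ for all }i\in[d]\bigr\}
\subseteq\PP^d.
$$
For small $\varepsilon>0$, the term of largest index in each $\ell_j$ dominates
the sum of the others on $T$, so $T\subseteq M$. By \eqref{eq:cohomologous},
$\int_T\eta=\int_T\omega\ne0$. By \eqref{eq:eta} and Cauchy's formula, the ratio
of these two integrals is the coefficient of $x^w$ in $hP_\Sy$. This
coefficient is thus equal to $1$, and so a monomial dividing $x^w$ occurs in
$P_\Sy$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
As explained at the beginning of Section~\ref{sec:putative}, we may work over
$\CC$. By Proposition~\ref{prop:critical} and Theorem~\ref{thm:critical}, every
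admissible system is feasible.
\end{proof}

\begin{remark}\label{rem:sharp}
The term $-1$ in \eqref{eq:hyp} cannot be replaced by $-2$, even for the single
set $J=[k]$. Indeed, take the $k$ forms $x_1-\zeta x_2$ with $\zeta^k=1$, all
with multiplicity one, and $w_1=w_2=k-1$. Every proper subset of $[k]$ has
nonnegative excess, $[k]$ has excess $-2$, and the product is $x_1^k-x_2^k$.

The assumption on the characteristic is also needed. The system consisting of
$p$ copies of $x_1+\cdots+x_{2p}$, with all multiplicities and capacities equal
to one, is admissible. In characteristic $p$ its product is
$x_1^p+\cdots+x_{2p}^p$.
\end{remark}

\subsection{Proof of the conjecture}\label{sec:final}

For a set $J$ of edges of a graph or hypergraph, let $N(J)$ be the set of edges
$f$ that meet some edge $e\in J$ with $e\ne f$. We first observe that the
inequality $|N(J)|\ge|J|$ need only be tested on matchings.

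\begin{lemma}\label{lem:matching}
If $|N(J)|<|J|$, then $J$ contains a set $J_0$ of pairwise disjoint edges with
$|N(J_0)|<|J_0|$.
\end{lemma}

\begin{proof}
Put $J_0:=J\setminus N(J)$. An edge of $J_0$ meets no other edge of $J$, so the
edges of $J_0$ are pairwise disjoint and $N(J_0)\cap J=\emptyset$. Both $N(J_0)$
and $J\setminus J_0$ lie in $N(J)$. Hence
$|N(J_0)|+|J|-|J_0|\le|N(J)|<|J|$.
\end{proof}

Let $G=(V,E)$ be a graph, with a variable $x_e$ for each edge. For every edge
$e=uv$, fix an order of its ends and set
$$
\ell_e:=\sum_{f\ni u}x_f-\sum_{f\ni v}x_f.
$$
The variable $x_e$ cancels, and $\supp(\ell_e)=N(\{e\})$.

\begin{proposition}\label{prop:graph}
If $G$ has no isolated edges, then a monomial with all exponents at most $2$
occurs in $\prod_{e\in E}\ell_e$.
\end{proposition}

\begin{proof}
Different components of $G$ use disjoint sets of variables, so we may assume
that $G$ is connected and has at least two edges. Let $\Sy$ be the system of the
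forms $\ell_e$, with all multiplicities $1$ and all capacities $2$. Then
$\ex_\Sy(J)=2|N(J)|-2|J|$.

\medskip
\noindent\textbf{Case 1: $|N(J)|\ge|J|$ for every $J\subseteq E$.}
The system is admissible, and Theorem~\ref{thm:criterion} applies.

\medskip
\noindent\textbf{Case 2: $|N(J)|<|J|$ for some $J\subseteq E$.}
By Lemma~\ref{lem:matching}, we may take $J$ to be a matching. Contract the
edges of $J$, and merge the vertices not covered by $J$, if there are any, into
a single vertex. The resulting multigraph $\Gamma$ is connected, and its edges
other than loops are those of $N(J)$. So $\Gamma$ has at most $|N(J)|+1\le|J|$
vertices. It follows that $J$ is a perfect matching, that $N(J)=E\setminus J$,
and that $\Gamma$ is a tree with vertex set $J$ and edge set $E\setminus J$.
Since $G$ is connected and has at least two edges, $\Gamma$ has an edge $f_0$.

We puncture $\supp(J)=E\setminus J$. In $\Sy_J$, the form of a vertex $e$ of
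$\Gamma$ is a signed sum of the variables of the edges of $\Gamma$ at $e$. A
term in the expansion of $P_{\Sy_J}$ is thus a choice of one incident edge by
each vertex of $\Gamma$. The monomial $x_{f_0}\prod_{f\in E\setminus J}x_f$
arises from exactly one choice: both ends of $f_0$ take $f_0$, and then, by
induction on the distance from $f_0$, every other edge is taken by its farther
end. So $\Sy_J$ is feasible.

In $\Sy^J$, the form of an edge of $\Gamma$ with ends $e$ and $e'$ is
$\pm(x_e-x_{e'})$. Fix a root $e_0\in J$. The monomial
$\prod_{e\in J\setminus\{e_0\}}x_e$ arises from exactly one term of $P_{\Sy^J}$,
in which every edge takes the end farther from $e_0$. So $\Sy^J$ is feasible,
and Lemma~\ref{lem:puncture}(2) shows that $\Sy$ is feasible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the polynomial
$$
Q:=\prod_{e=uv\in E}(c_u-c_v+\ell_e).
$$
Its homogeneous part of top degree is $\prod_e\ell_e$. By
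Proposition~\ref{prop:graph}, a monomial of degree $\deg(Q)$ with all exponents
at most $2$ occurs in $Q$. Since every list has three elements,
Proposition~\ref{prop:CN} gives values $x_e\in L_e$ at which no factor of $Q$
vanishes. These are the required weights.
\end{proof}

Taking $\F=\mathbb R$ proves Conjecture~\ref{conj:list}. Taking in addition
$c_v=0$ and $L_e=\{1,2,3\}$ gives a new proof of Keusch's theorem.

\subsection{Further consequences}

A vertex colouring of a hypergraph is \textbf{proper} if no edge is
monochromatic. Kalkowski, Karo\'nski and Pfender~\cite{KKPh} showed that the
weights $1,\ldots,\max\{5,r+1\}$ suffice to induce a proper colouring of an
$r$-uniform hypergraph without isolated edges. For $r=3$ they conjectured that
$1,2,3$ suffice; see also~\cite{BDFH}. This holds for every $r$, and with lists.

\begin{corollary}\label{cor:hyper}
Let $r\ge2$, and let $(V,E)$ be an $r$-uniform hypergraph without isolated
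edges. For each $e\in E$, let $L_e$ be a set of three positive real numbers.
Then there are $x_e\in L_e$ such that the sums $s_v:=\sum_{e\ni v}x_e$ form a
proper colouring.
\end{corollary}

\begin{proof}
Suppose that an edge $e$ contains a vertex $u$ of degree one. As $e$ is not
isolated, it also contains a vertex $v$ of larger degree, and $s_u<s_v$ for all
positive weights. It therefore suffices to consider the set $E'$ of edges all of
whose vertices have degree at least two.

Let $J_0\subseteq E'$ consist of pairwise disjoint edges. Each of the $r|J_0|$
vertices covered by $J_0$ lies in an edge of $N(J_0)$, and these edges have size
$r$. So $|N(J_0)|\ge|J_0|$. By Lemma~\ref{lem:matching}, $|N(J)|\ge|J|$ for all
$J\subseteq E'$. Hall's theorem now gives an injection $\psi:E'\to E$ with
$\psi(e)\in N(\{e\})$.

For $e\in E'$, the edges $e$ and $\psi(e)$ are distinct, meet, and have the same
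size. Choose $u\in e\cap\psi(e)$ and $v\in e\setminus\psi(e)$, and put
$\ell_e:=s_u-s_v$. This form involves $x_{\psi(e)}$, so any $t$ of the forms
$\ell_e$ involve at least $t$ variables. Apply Theorem~\ref{thm:criterion} with
multiplicities $1$ and capacities $2$, and then Proposition~\ref{prop:CN}. We
obtain weights for which $\ell_e\ne0$ for all $e\in E'$.
\end{proof}

We next state the criterion in terms of generalized Hamming weights. This is a
characteristic-zero counterpart of~\cite[Theorem~7]{Yu3}, which gives the same
conclusion for $m=2$ in characteristic three when $d_t(\C)\ge4t-2$.

\begin{corollary}\label{cor:kahn}
Let $m\ge1$, and let $B$ be a generator matrix of a $k$-dimensional code
$\C\subseteq\F^n$ with
$$
d_t(\C)\ge(m+1)t-1\qquad\text{for every }t\in[k].
$$
Then the matrix obtained by repeating each row of $B$ exactly $m$ times has an
$mk\times mk$ submatrix with nonzero permanent. In particular, if $A$ and $A'$
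are nonsingular $k\times k$ matrices over $\F$, then $(A\mid A')$ has a
$k\times k$ submatrix with nonzero permanent.
\end{corollary}

\begin{proof}
Let $\ell_1,\ldots,\ell_k$ be the rows of $B$. Any $t$ of them span a subcode of
dimension $t$, so \eqref{eq:hyp} holds with multiplicities $m$ and capacities
$1$. Hence a monomial $\prod_{i\in I}x_i$ occurs in $\prod_j\ell_j^m$. Its
coefficient is the permanent of the columns indexed by $I$ in the matrix with
repeated rows. For the last assertion, the code generated by $(A\mid A')$ has
two disjoint information sets, so $d_t(\C)\ge2t$, and we take $m=1$.
\end{proof}

For a hypergraph $\mathcal H=(V,E)$, let $\operatorname{ed}(\mathcal H)$ be the
maximum, over nonempty $U\subseteq V$, of the number of edges contained in $U$
divided by $|U|$. The \textbf{Alon--Tarsi number} of a nonzero homogeneous
polynomial is the least $a$ such that a monomial with all exponents smaller than
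$a$ occurs in it. Anholcer et al.~\cite{ABG} conjectured the bound
$2\lceil\operatorname{ed}(\mathcal H)\rceil+1$ for the polynomials below.

\begin{corollary}\label{cor:AT}
For each edge $e$ of $\mathcal H$, let $\ell_e$ be a nonzero linear form over
$\F$ with support $e$. Then the Alon--Tarsi number of $\prod_{e\in E}\ell_e$ is
at most $\lceil2\operatorname{ed}(\mathcal H)\rceil+1$.
\end{corollary}

\begin{proof}
Every $J\subseteq E$ satisfies
$|J|\le\operatorname{ed}(\mathcal H)\,|\supp(J)|$. So \eqref{eq:hyp} holds with
multiplicities $1$ and capacities $\lceil2\operatorname{ed}(\mathcal H)\rceil$.
\end{proof}

\begin{remark}
Characteristic zero enters through Proposition~\ref{prop:BD} and
Lemma~\ref{lem:raise}. We make no claim about Kahn's conjecture, or the
conjecture of~\cite{ABG}, in positive characteristic. Nor does the criterion
settle the second conjecture of Wong and Zhu~\cite{WZ1}, in which vertices and
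edges all have lists of size two. In that setting the total capacity is
$|V|+|E|$, so \eqref{eq:hyp} fails once $|E|>|V|+1$.
\end{remark}

\section*{Declaration on the use of AI}
This paper was written by an AI model. No proof in it relies on a computer
calculation.

\end{document}
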